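# Lax tensor products of $(\infty,n)$-categories and vector fields on spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Gray tensor product, which governs lax transformations of higher categories, is not even braided. We determine how commutative a lax tensor product can be. Roughly, a biclosed monoidal structure on $(\infty,n)$-categories is *lax in dimension $p$* if two $p$-morphisms commute up to a freely adjoined $2p$-morphism. We prove that for $n\geq 2p$ there is an $\mathbb E_d$-monoidal structure of this kind if and only if the sphere $S^{p-1}$ admits $d-1$ linearly independent vector fields. In particular, $(\infty,4)$-categories have a braided lax tensor product, every finite degree of commutativity occurs in high enough dimensions, and no such product is symmetric.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Directed homotopy types of flows. 4. Construction of the tensor products. 5. Obstructions to commutativity.

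## 1. Introduction

In a higher category we can ask for a diagram to commute only up to a non-invertible cell. The resulting lax transformations are governed by the Gray tensor product [Gra74], which is now available for $(\infty,2)$-categories [GHL21] and in all higher dimensions [Cam23, KN26].

The price of laxness is commutativity. The Gray product has two different internal Homs, the lax and the oplax one. This asymmetry runs through the theory of fibrations, lax colimits and Kan extensions of Abellán, Haugseng and Martini [AHM26], where lax functor categories commute with oplax ones rather than with each other. It also has structural consequences. The usual way of iterating enrichment needs a braiding, so it does not apply to Gray-enriched categories [GH25], and Masuda's tensor product of categorical spectra is constructed only as an associative product [Mas26]. The cartesian product is symmetric, but it is not lax at all.

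Our goal is to find out how far laxness and commutativity can be combined. The answer is given by the Radon–Hurwitz numbers.

#### Lax tensor products

Write $\mathrm{Cat}_n$ for the $\infty$-category of $(\infty,n)$-categories, where $n\le\omega$. Let $C_m$ be the free $m$-morphism, and let $\vec S^m:=C_m/\partial C_m$ be the *directed $m$-sphere*.

**Definition.** Let $p\ge1$ and $2p\le n$. A presentably monoidal (equivalently, biclosed) structure $\otimes$ on $\mathrm{Cat}_n$ is *lax in dimension $p$* if:

- **(a)** its unit is terminal, and the canonical maps $X\otimes Y\to X\times Y$ are equivalences on classifying spaces;
- **(b)** the cofibre of $\partial C_p\otimes C_p\amalg_{\partial C_p\otimes\partial C_p}C_p\otimes\partial C_p\to C_p\otimes C_p$ is $\vec S^{2p}$.

For $p=1$, condition (b) expresses that the square $C_1\otimes C_1$ is filled by a free $2$-morphism. The Gray product on $\mathrm{Cat}_\omega$ is lax in every dimension (see [Mas26]).

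For $p=2^{4a+b}m$ with $m$ odd and $0\le b\le3$, the *Radon–Hurwitz number* is $\rho(p):=8a+2^b$. By Adams's theorem [Ada62], $S^{p-1}$ admits exactly $\rho(p)-1$ linearly independent vector fields.

**Theorem A.** *Let $p,d\geq1$ and $2p\le n\le\omega$. There is a presentably $\mathbb E_d$-monoidal structure on $\mathrm{Cat}_n$ that is lax in dimension $p$ if and only if $d\le\rho(p)$.*

We prove necessity in §5. Most of the paper is devoted to sufficiency, in the following more precise form.

**Theorem B.** *For $2p\le n\le\omega$ there is a presentably $\mathbb E_{\rho(p)}$-monoidal structure $\otimes_p$ on $\mathrm{Cat}_n$, with terminal unit, such that:*

1. *$C_p\otimes_pC_p$ is obtained from $\partial C_p\otimes_p C_p\amalg_{\partial C_p\otimes_p\partial C_p} C_p\otimes_p\partial C_p$ by attaching one $2p$-morphism, the interchanger;*
2. *$X\otimes_pY\to X\times Y$ is the localization at the interchangers of all pairs of $p$-morphisms;*
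3. *this map is an equivalence if $X$ or $Y$ is an $(\infty,p-1)$-category.*

#### Consequences

The values of $\rho$ give the following.

**Corollary C.**

1. *$\mathrm{Cat}_4$ has a braided biclosed structure that is lax in dimension $2$.*
2. *For every $d$ and all large $n$, $\mathrm{Cat}_n$ has a biclosed $\mathbb E_d$-monoidal structure that is lax in some dimension.*
3. *No biclosed structure that is lax in some dimension is symmetric.*
4. *There is a biclosed $\mathbb E_p$-monoidal structure that is lax in dimension $p$ exactly when $p\in\{1,2,4,8\}$.*

Enrichment in a presentably $\mathbb E_d$-monoidal $\infty$-category yields a presentably $\mathbb E_{d-1}$-monoidal one [GH15, §5.7]. Theorem B therefore gives a theory of lax functor categories with the symmetry that the Gray product lacks.

**Corollary D.** *For even $p$, the left and right internal Homs of $\otimes_p$ are naturally equivalent. Writing $\mathrm{Fun}^{(p)}$ for either, we have*
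$$\mathrm{Fun}^{(p)}(A,\mathrm{Fun}^{(p)}(B,X))\simeq\mathrm{Fun}^{(p)}(B,\mathrm{Fun}^{(p)}(A,X)).$$
*Moreover, enrichment starting from $(\mathrm{Cat}_n,\otimes_p)$ can be iterated $\rho(p)$ times.*

We also show that a product satisfying (a), for which *all* smash powers of some $\vec S^p$ are directed spheres, is at most braided (Proposition 5.2).

#### Method and earlier work

We picture a composite of $p$-morphisms as a configuration of particles in $\mathbb R^p$. To form a tensor product, we superimpose such configurations and let them move in a $p$-dimensional time. Each tensor factor moves with its own velocity, which is a $p\times p$ matrix. If differences of velocities are invertible, then particles from different factors collide at isolated times, and each collision becomes a non-invertible $2p$-morphism. A $d$-dimensional linear space of nonsingular matrices thus lets configurations of points in $\mathbb R^d$ parametrize tensor products.

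Drawing interchangers as crossings is standard for string and manifold diagrams [DD22]. Our nerves are modelled on those of cobordism categories [GRW10]. Building a lax monoidal structure from a coloured operad follows McClure–Smith [MS04] and Batanin–Cisinski–Weber [BCW09]. The relation between Radon–Hurwitz numbers and bundles over configuration spaces is classical [CCKN83].

Biclosed structures in low dimensions are studied in [FKL80, BG15]. The closest earlier result on commutativity known to us is Masuda's theorem that $\vec S^1$ commutes past the Gray product up to a duality [Mas26]; he also raises the question of commutative variants.

We expect $\otimes_p$ to be a localization of the Gray product. We neither prove nor use this.

## 2. Preliminaries

We fix our model of higher categories in §2.1. In §2.2 we give a fibrewise criterion for equivalences, and in §2.3 a way to turn a lax monoidal structure into a monoidal one.

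### 2.1. Higher categories as multisimplicial objects

**Notation 2.1.** Fix $p\ge1$ and $2p\le n\le\omega$, where $\mathrm{Cat}_\omega$ is the limit of the $\mathrm{Cat}_m$ along the core functors.

- We put $\mathcal V:=\mathrm{Cat}_{n-p}$. It contains $\mathrm{Cat}_p$ as a full subcategory closed under limits and colimits.
- We put $\mathcal P:=\mathrm{Fun}((\Delta^{\times p})^{\mathrm{op}},\mathcal V)$, with representable objects $\Delta[a]$.
- A *cube* is an object $\Delta[\epsilon]$ with $\epsilon\in\{0,1\}^p$. We write $\mathbf 1:=(1,\dots,1)$ and $\square:=\Delta[\mathbf 1]$, and call the other cubes *proper*.
- An object $X\in\mathcal P$ is *Segal* if it is a Segal object in each direction. It is *globular* if, whenever $b_j=0$, the value $X_b$ is an $\infty$-groupoid independent of $b_{j+1},\dots,b_p$. It is *low* if it is constant in the last direction.

We use the following standard facts [Rez01, GH15, Hau15, Hau18].

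**(S1)** The Segal objects form a localization of $\mathcal P$, and the localization functor preserves finite products. The maps it inverts are the *Segal equivalences*. They are generated by the inclusions $\Delta[a']\cup\Delta[a'']\subseteq\Delta[a]$ obtained by cutting one direction at an interior vertex, multiplied by objects $K\in\mathcal V$. The objects $\Delta[\epsilon]\times K$ generate the Segal objects under colimits.

This localization preserves globular objects, because evaluation at $b_j=0$ and its right adjoint both preserve Segal objects. We write $\mathcal F$ for the $\infty$-category of globular Segal objects.

**(S2)** $\mathrm{Cat}_n$ is the localization of $\mathcal F$ at the maps $\Sigma^{j-1}J\to C_{j-1}$ for $1\le j\le p$. Here $J$ is the nerve of the free isomorphism and $\Sigma$ is categorical suspension. This localization preserves finite products.

The left adjoint $\mathcal P\to\mathrm{Cat}_n$ takes the pushout-product of $\partial\square\to\square$ and $\partial C_q\to C_q$ (the latter in $\mathcal V$) to $\partial C_{p+q}\to C_{p+q}$. In $\mathcal P$ we have $C_p\simeq\square\amalg_{\partial\square}\partial C_p$.

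**(S3)** For an $\infty$-groupoid $B$ we have $\mathcal V_{/B}\simeq\mathrm{Fun}(B,\mathcal V)$.

We reserve the letter $L$ for the analogous left adjoint from $p$-fold simplicial *spaces* to $\mathrm{Cat}_p$. It inverts Segal equivalences and preserves products of globular objects.

### 2.2. Families of spaces

Manifolds may have corners. A *family* over a manifold $B$ is a disjoint union of open subsets of products $B\times G$, with $G$ a manifold.

**Lemma 2.2.** *Let $F$ be a colimit-preserving functor from presheaves on a small category $D$ to a compactly generated $\infty$-category $\mathcal C$. Consider a cocone of $D^{\mathrm{op}}$-diagrams of families over $B$. If $F$ takes each of its fibres to a colimit diagram, then $F$ takes the cocone to a colimit diagram. In particular, a map that is fibrewise inverted by $F$ is inverted by $F$.*

*Proof.* For a family $\pi\colon N\to B$, the functor $\pi^*$ on sheaves of spaces has a left adjoint $\pi_\sharp$. The stalks of $\pi_\sharp(*)$ are the homotopy types of the fibres. Its image under the left adjoint of the constant sheaf functor is the homotopy type of $N$. Both claims are clear for the product of an open subset of $B$ with a contractible manifold, and follow in general by taking colimits.

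Now apply $F$ to obtain a cocone in $\mathrm{Shv}(B)\otimes\mathcal C$. Stalks detect equivalences there, since $\mathrm{Shv}(B)$ is hypercomplete and $\mathcal C$ is compactly generated. So this cocone is a colimit diagram, and so is its image in $\mathcal C$. ∎

A diagram of open subsets of a space is a *good cover* if, for each point, the subsets containing it are indexed by a weakly contractible category. A basis is an example. The space is the homotopy colimit of any good cover [Lur17, Theorem A.3.1].

### 2.3. Localizing a locally cocartesian fibration

The next lemma is a variant of fibrewise localization [Hin16, AHM26].

**Lemma 2.3.** *Let $\mathcal E\to\mathcal B$ be a locally cocartesian fibration, with a class of morphisms $W_b$ in each fibre. Suppose that the transport functors preserve these classes, and that the comparison maps $(gf)_!x\to g_!f_!x$ lie in them. Then $b\mapsto\mathcal E_b[W_b^{-1}]$ is a functor on $\mathcal B$.*

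*Proof.* By [Lur09, Theorem 3.8.1], the fibration is classified by a functor to the $(\infty,2)$-category of $\infty$-categories from the one presented by $\mathcal B$ with its minimal scaling. Such a functor comes from a functor on $\mathcal B$ exactly when it inverts the $2$-morphisms given by the $2$-simplices.

Our functor lifts to marked $\infty$-categories, with all natural transformations as $2$-morphisms, since the forgetful functor is locally fully faithful. Localization is a $2$-functor, and composing with it inverts the comparison maps. ∎

## 3. Directed homotopy types of flows

In this section we assign an $(\infty,p)$-category to a space with an $\mathbb R^p$-action and a locus of collisions. We treat a single orbit in §3.1 and the general case in §3.2.

### 3.1. Grids

**Definition 3.1.** For $\tau\in\Delta^{\times p}$, a *$\tau$-grid* $g$ consists of real numbers $g^j_0\le\dots\le g^j_{\tau_j}$ for $1\le j\le p$.

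- Its *box* is $\prod_j[g^j_0,g^j_{\tau_j}]$.
- Its *walls* consist of the points of the box whose $j$th coordinate is one of the $g^j_i$, for some $j$.
- Its *chambers* are indexed by $\mathrm{Ch}(\tau):=\prod_j\{1,\dots,\tau_j\}$, which is also the set of $\tau$-simplices of $\square$ outside $\partial\square$.

For $\Omega\subseteq\mathbb R^p$ open and $K\subseteq\mathbb R^p$ closed, let $G(\Omega,K)$ be the $p$-fold simplicial space of grids whose box lies in $\Omega$ and whose walls miss $K$.

If some $\tau_j$ is $0$, the walls fill the box, so $G(\Omega,K)_\tau\simeq\Omega\setminus K$. Thus $G(\Omega,K)$ is globular.

**Lemma 3.2.** *Suppose the slab $\{t:\alpha<t_j<\beta\}$ misses $K$, where $\alpha<\beta$. Put $\Omega^-:=\Omega\cap\{t_j<\beta\}$ and $\Omega^+:=\Omega\cap\{t_j>\alpha\}$. Then*
$$LG(\Omega,K)\simeq LG(\Omega^-,K)\amalg_{LG(\Omega^-\cap\Omega^+,K)}LG(\Omega^+,K).$$

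*Proof.* The union $G(\Omega^-,K)\cup G(\Omega^+,K)$ is levelwise a homotopy pushout. We show that its inclusion is a Segal equivalence in direction $j$. By Lemma 2.2 we may fix the walls in the other directions.

What remains is a simplicial space whose vertices form an open subset of $\mathbb R$. It is levelwise equivalent to a disjoint union of nerves of linear orders, whose elements are the components of that subset. If a simplex spans $(\alpha,\beta)$, then this interval lies in a single component $i$. On the linear order $I$ containing $i$, the inclusion is the Segal equivalence $I_{\le i}\cup_{\{i\}}I_{\ge i}\subseteq I$. On the other linear orders it is the identity. ∎

A *sieve* on $\Omega$ is an open family $\mathfrak B$ of closed boxes in $\Omega$ that contains all points and is closed under passing to smaller boxes. We write $G_{\mathfrak B}\subseteq G$ for the grids whose box lies in $\mathfrak B$.

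**Proposition 3.3.** *Let $S\subseteq\Omega$ be finite. Let $G^{\le1}(\Omega,S)\subseteq G(\Omega,S)$ consist of the grids whose box contains at most one point of $S$.*

1. *$G^{\le1}(\Omega,S)$ is obtained from the constant object $\Omega\setminus S$ by attaching one copy of $\square$ along $\partial\square$ for each point of $S$. Its inclusion in $G(\Omega,S)$ is an $L$-equivalence.*
2. *$G_{\mathfrak B}(\Omega,S)\to G(\Omega,S)$ is an $L$-equivalence for every sieve $\mathfrak B$.*
3. *$LG(\Omega,S)\to LG(\Omega,\emptyset)\simeq\Omega$ is an equivalence on classifying spaces.*

*Proof.* Shrinking grids gives
$$G^{\le1}(\Omega,S)_\tau\simeq(\Omega\setminus S)\amalg\big(S\times\mathrm{Ch}(\tau)\big),$$
naturally in $\Omega$. This proves the first claim in (1). It also shows that $G^{\le1}$ takes the decomposition of Lemma 3.2 to a pushout. Any two points of $S$ are separated by a slab missing $S$, so the second claim follows by induction on $|S|$.

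For (2), the same shrinking shows that $G^{\le1}_{\mathfrak B}\to G^{\le1}$ is a levelwise equivalence. Consider the open rectangles $R$ all of whose closed boxes lie in $\mathfrak B$. The objects $G(R,S\cap R)$ form levelwise a good cover of $G_{\mathfrak B}$, and similarly for $G^{\le1}_{\mathfrak B}$. Hence $G_{\mathfrak B}^{\le1}\to G_{\mathfrak B}$ is an $L$-equivalence by (1).

For (3), multilinear interpolation gives an equivalence from the geometric realization of $G(\Omega,\emptyset)$ to $\Omega$. It takes the attaching map for $s\in S$ to the boundary of a small box around $s$. ∎

### 3.2. Flow spaces

**Definition 3.4.** A *flow space* $M=(E,M,U)$ consists of a space $E$ with an action of $\mathbb R^p$, written additively, and subsets $U\subseteq M\subseteq E$. The points of $M\setminus U$ are *collisions*. Morphisms are equivariant maps preserving both subsets, and products are formed componentwise.

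The *nerve* of $M$ is the $p$-fold simplicial space
$$N(M)_\tau:=\{(m,g): m+\mathrm{box}(g)\subseteq M,\ m+\mathrm{walls}(g)\subseteq U\}.$$
We put $\Pi(M):=LN(M)$, and call $g$ the *time grid*.

We say that $M$ is *tame* if $E$ is a manifold, $M$ and $U$ are open, and each set $S_m:=\{t:m+t\in M\setminus U\}$ is finite. In that case $N(M)$ is a family over $E$. Its fibre at $m$ is $G(\Omega_m,S_m)$, where $\Omega_m:=\{t:m+t\in M\}$.

**Proposition 3.5.** *Let $M$ and $M'$ be tame.*

1. *$\Pi$ takes good covers of $M$ to colimits.*
2. *$\Pi(M\times M')\to\Pi(M)\times\Pi(M')$ is an equivalence.*

*Proof.* Part (1) holds on each fibre by Proposition 3.3(1), so it follows from Lemma 2.2.

For (2), replace $M$ by $\{(m,s)\in E\times\mathbb R^p:m+s\in M\}$, with $\mathbb R^p$ acting on $s$ only, and do the same for $M'$. This does not change the levelwise homotopy types of the nerves. Lemma 2.2 over $E\times E'$ now reduces us to open subsets of $\mathbb R^p$ with the translation action.

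By (1), we may assume that these subsets are convex and contain at most one collision each. By scaling, we may assume that they are all of $\mathbb R^p$. Restrict to strictly increasing grids, which changes no homotopy type. Then $N(M)_\tau$ and $N(M')_\tau$ are fibre bundles over the contractible space of grids, and $N(M\times M')_\tau$ is their fibre product. So $N(M\times M')\to N(M)\times N(M')$ is a levelwise equivalence. Finally, $L$ preserves products of globular objects. ∎

We call a flow space *linear* if:

- $E$ is a finite-dimensional vector space and $M$ is open;
- the action is by translation along a linear map $v\colon\mathbb R^p\to E$;
- the collisions are the points of $M$ on a finite set $\mathcal H$ of linear subspaces of codimension $p$, each complementary to the image of $v$.

A *crossing* of $H\in\mathcal H$ is a $\mathbf 1$-simplex of the nerve whose box contains exactly one collision, and this collision lies on $H$ only. It defines a $p$-morphism of $\Pi(M)$. Up to homotopy, we may take the collision to be generic in $H$ and the box to be arbitrarily small.

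**Proposition 3.6.** *For linear flow spaces we have the following.*

1. *If $\mathcal H\subseteq\mathcal H'$, then $\Pi(M,\mathcal H')\to\Pi(M,\mathcal H)$ is the localization at the crossings of the subspaces in $\mathcal H'\setminus\mathcal H$.*
2. *Let $v$ depend continuously on a point of a contractible manifold $I$, always remaining complementary to all $H\in\mathcal H$. Write $M_I$ for the resulting flow space $M\times I$. Then $\Pi(M_i)\to\Pi(M_I)$ is an equivalence for every $i\in I$.*

*Proof.* (1) Let $U$ be the complement of $\bigcup\mathcal H$ in $M$. By Proposition 3.3 and Lemma 2.2, the map is a cobase change of $\Pi(U,\mathcal H')\to U$, and the latter exhibits $U$ as the classifying space.

The $(\infty,p)$-category $\Pi(U,\mathcal H')$ is generated by an $\infty$-groupoid and the $\mathbf 1$-simplices of the nerve. After a small perturbation, such a simplex can be subdivided into crossings and simplices without collisions. So inverting the crossings inverts everything in $\Pi(U,\mathcal H')$.

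(2) We induct on the maximal number of subspaces through a point of $M$. The case $0$ is clear. By Proposition 3.5(1), we may assume that $M$ is convex and contains a point lying on all the subspaces that meet $M$. Discard the other subspaces, and let $\Sigma$ be the intersection of the remaining ones. Scaling about that point lets us replace $M$ by $E$.

The simplices whose box meets $\Sigma$ form a closed submanifold of $N(E_I)_\tau$. It is parametrized by a point of $I$, a point of $\Sigma$, a grid, and a time inside a chamber, since an orbit through $\Sigma$ has no other collision. It is therefore equivalent to $I\times\mathrm{Ch}(\tau)$, with normal space $E/(\Sigma+v\mathbb R^p)$.

The same description holds over $i$. So the inclusion of the fibre is an equivalence on these submanifolds and on their normal sphere bundles. Hence $N(E_i)\to N(E_I)$ is levelwise a cobase change of $N((E\setminus\Sigma)_i)\to N((E\setminus\Sigma)_I)$. The latter is an $L$-equivalence by induction. ∎

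## 4. Construction of the tensor products

In this section we prove Theorem B. We define an operad of moving configurations in §4.1 and extract multilinear functors from it in §4.2. We show that these respect Segal equivalences in §4.3 and are associative in §4.4. In §4.5 we pass to $\mathrm{Cat}_n$.

Put $d:=\rho(p)$. By the Radon–Hurwitz construction [Rad22], there is a $d$-dimensional linear subspace $W\subseteq\mathrm{End}(\mathbb R^p)$ that contains the identity and whose non-zero elements are invertible. We fix such a $W$, with a Euclidean norm.

### 4.1. An operad of moving configurations

**Construction 4.1.** A *colour* $c$ consists of a radius $r>0$ and, for each direction $1\le j\le p$, a finite list of *slots*. A slot is a bounded open interval centred at $0$. The *shape* of $c$ is the object of $\Delta^{\times p}$ recording the numbers of slots. The colours of a given shape form a contractible space.

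Let $c_1,\dots,c_k,c$ be colours with radii $r_1,\dots,r_k,r$ and shapes $a_1,\dots,a_k,b$. An *operation* $(c_1,\dots,c_k)\to c$ consists of:

- *velocities* $v_i\in W$, such that the open discs of radius $r_i$ about $v_i$ are disjoint and lie in the disc of radius $r$ about $0$;
- maps $f_i\colon b\to a_i$ in $\Delta^{\times p}$;
- for each $i$ and each slot $s$ of $c$ in direction $j$, translations $x_\alpha\in\mathbb R$ that place the slots $\alpha$ of $c_i$ with $f_i^j(s-1)<\alpha\le f_i^j(s)$ disjointly and in order inside $s$.

A time $t\in\mathbb R^p$ acts on the unconstrained data by $x_\alpha\mapsto x_\alpha+(v_it)_j$. An operation is a *collision* if there are $i\ne i'$ such that, in every direction, some slot of $c$ contains overlapping slots of $c_i$ and $c_{i'}$.

Operations compose by adding velocities and translations and composing the maps $f_i$. Composition is equivariant. A collision of a composite forces a collision of the outer operation or of one of the inner ones. We thus have an operad in flow spaces, with a space of colours.

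We need two simplified versions of the spaces of operations.

- In $M(a_1,\dots,a_k;b)$, the velocities are any $k$ distinct points of $W$. Each slot of $c$ is replaced by a copy of $\mathbb R$, and each placed slot by a point, which we call a *line*. A *vertex* of the $i$th input is a choice of one of its lines in every direction. A collision is a coincidence of vertices of two different inputs.
- The space $T(a_1,\dots,a_k)_b$ is defined in the same way, except that the slots are the intervals between consecutive walls of a variable $b$-grid $w$, the *space grid*. Deleting and repeating walls makes $T(a_1,\dots,a_k)$ a $p$-fold simplicial flow space.

A subscript $v$ indicates fixed velocities. Since $v_i-v_{i'}$ is invertible, each component of $M_v$ is linear. The same holds for $T_v$ after restricting to strictly increasing $w$, which changes no levelwise homotopy type.

**Lemma 4.2.** *Consider the flow space of composable forests of operations of a fixed combinatorial type, with all colours allowed to vary. Forgetting radii and lengths maps it to a product of spaces $M(a_1,\dots,a_k;b)$, one for each operation. This map is a levelwise equivalence on nerves.*

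*The same holds if the root colours are replaced by space grids, or the slots of the leaves by lines. It also holds if we fix the velocities at the roots and confine the others to sets closed under multiplication by $(0,1]$.*

*Proof.* Choose an operation in the forest. Multiply the sizes of its input colours, and all data further from the root, by a number in $(0,1]$. This *shrinking* preserves the nerves on both sides and is homotopic to the identity. The same is true of enlarging a root colour.

In a compact family of simplices of the target, the lines stay bounded during the time box. Distinct lines of the same input in the same slot, and distinct velocities, stay a positive distance apart. So do vertices of different inputs at times on the walls. Working outwards from the roots, we can therefore shrink the family until assigning a common small size to the inputs of each operation defines a lift.

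For a compact family in the source, sufficient shrinking lets us move its sizes linearly to those of such a lift. Indeed, for fixed positions and velocities the containment and disjointness conditions are linear in the sizes, and small sizes create no collisions. Hence all relative homotopy groups vanish. The argument is unchanged in the variants. ∎

### 4.2. The multilinear functors

For a finite set $S$, consider the category in flow spaces whose objects are finite lists of colours labelled by $S$. A morphism is a label-preserving map of index sets together with an operation for each element of the target list. This category is functorial in partially defined maps of the sets $S$.

Apply $\Pi$ to the spaces of composable chains. By Lemma 4.2 and Proposition 3.5(2), we obtain $\mathcal V$-enriched categories that together form a symmetric monoidal $\mathcal V$-category $\mathcal A$.

Keeping only the discs gives a symmetric monoidal functor $\pi\colon\mathcal A\to\mathcal B$, where $\mathcal B$ is the symmetric monoidal envelope of $\mathbb E_d$. Unary operations have no collisions. So the full subcategory of $\mathcal A$ on lists of length one is $(\Delta^{\times p})^{\mathrm{op}}$. Write $\iota$ for its inclusion.

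**Proposition 4.3.** *There is a map of $\infty$-operads $\mathcal O^\otimes\to\mathbb E_d^\otimes$ that is a locally cocartesian fibration with underlying $\infty$-category $\mathcal P^{\mathrm{op}}$. Transport along $e\in\mathbb E_d(k)$ is opposite to a functor $\otimes_e\colon\mathcal P^k\to\mathcal P$ that is $\mathcal V$-linear and preserves colimits in each variable. If $v$ is the configuration of centres of $e$, then*
$$\otimes_e(\Delta[a_1],\dots,\Delta[a_k])_b\simeq\Pi\big(T_v(a_1,\dots,a_k)_b\big).$$
*The comparison maps*
$$\phi\colon\otimes_e(\dots,\otimes_{e'}(\dots),\dots)\to\otimes_{e\circ_ie'}(\dots)$$
*are induced by composition of operations.*

*Proof.* Taking enriched presheaves is a symmetric monoidal functor from $\mathcal V$-categories to presentable $\mathcal V$-modules ([Hin23]; see also [Sto25, §4.1]). Hence
$$\pi_!\colon\mathrm{Fun}_{\mathcal V}(\mathcal A,\mathcal V)\to\mathrm{Fun}(\mathcal B,\mathcal V)$$
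is symmetric monoidal for Day convolution. Let $\mathcal K$ be the symmetric monoidal $\infty$-category of triples $(F,\beta,\pi_!F\to\mathcal B(\beta,-))$ with $\beta\in\mathcal B^{\mathrm{op}}$.

Each $X\in\mathcal P$ gives an object $\tilde X$ of $\mathcal K$, with $F=\iota_!X$ and $\beta=\langle1\rangle$. Let $\mathcal O$ be the full suboperad of $\mathcal K^{\mathrm{op}}$ on these objects. It maps to $\mathbb E_d$.

By adjunction, the space of maps $\tilde Y\to\tilde X_1\otimes\dots\otimes\tilde X_k$ over $e$ is $\mathrm{Map}(Y,\otimes_e(X_1,\dots,X_k))$, where
$$\otimes_e(X_1,\dots,X_k)_b:=\mathrm{fib}_e\Big(\int^{a_1,\dots,a_k}\mathcal A((a_1,\dots,a_k),b)\times\prod_iX_{i,a_i}\longrightarrow\mathbb E_d(k)\Big).$$
By (S3), this proves everything except the formula in terms of $T$.

Operations whose output is a space grid can be composed with operations on the input side, and they form a $p$-fold simplicial object. For one input of shape $a$, this object is $\Delta[a]$. By the Yoneda lemma and Lemma 4.2, these operations therefore compute $\mathcal A((a_1,\dots,a_k),-)$, compatibly with composition in the inputs. Lemma 4.2 also lets us replace the input slots by lines.

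Finally, by Proposition 3.6(2), the objects $\Pi(T_v)$ form a local system on the configuration space of $W$, with colimit $\Pi(T)$. By (S3), they are the homotopy fibres. ∎

**Observation 4.4.** Forgetting the lines of the first input, but remembering $f_1$, gives a natural map
$$\psi\colon\otimes_e(X,Z_1,\dots,Z_m)\to X\times\otimes_{e^-}(Z_1,\dots,Z_m),$$
where $e^-$ omits the first disc. There are similar maps for the other inputs.

If $X=\Delta[a]$ with $a_p=0$, then $X$ has no vertices. Its lines then contribute only a convex factor to each component of $M$, so $\psi$ is an equivalence. By taking colimits, $\psi$ is an equivalence for every low $X$.

Similarly, if some $b_j$ is $0$, then there are no vertices at all, and $\otimes_e(X_1,\dots,X_k)_b\simeq\prod_iX_{i,b}$. Thus $\otimes_e$ preserves globular objects.

**Observation 4.5.** A generic crossing in $T_b$ with a small time box is obtained, by deleting walls, from a crossing in some $T_{b'}$ whose collision lies in a chamber containing only the colliding lines. The restrictions of this finer crossing to all other chambers and faces have no collisions, so they are invertible.

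A morphism in a limit is invertible if its components are. So a map to a Segal object inverts the crossing as soon as it inverts its restriction to that one chamber.

### 4.3. Segal equivalences

Fix the velocities. The nerve $N$ of $T(a_1,\dots,a_k)$ has a space index $b$ and a time index $\tau$. Applying $L$ in the time directions gives an object of $\mathcal P$. For a set $\Lambda$ of edges of the $a_i^j$, let $N^\Lambda\subseteq N$ be the part where not all the corresponding lines are placed.

**Lemma 4.6.** *The following inclusions become Segal equivalences in $\mathcal P$.*

1. *$N^\Lambda\subseteq N$, where $\Lambda$ consists of two consecutive lines of one input in one direction.*
2. *$N^\Lambda\subseteq N^0$, where the inputs are $(\square,\square)$, the set $\Lambda$ consists of all lines, and $N^0$ consists of the simplices with no collision in the time box.*

*Proof.* We first give positions to the unplaced lines too. They are kept in order and outside the space box, and collisions outside the space box are ignored. This is a convex choice, so it changes nothing levelwise. The positions $x$ of the lines are now independent data from $w$.

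Call $(x,g)$ *separated* if, in some direction, $\Lambda$ has two lines and there is a point between them that no line meets during the time box. Let $N'$ be the union of $N^\Lambda$ and the separated simplices. Write $N^*$ for $N$ in case (1) and for $N^0$ in case (2).

Fix $x$ and $w$. At any admissible time when all lines of $\Lambda$ are inside the space box, two of them have the same direction and different positions. All sufficiently small boxes around that time are then separated. So the fibre of $N'$ is cut out of the fibre of $N^*$ by a sieve. By Proposition 3.3(2) and Lemma 2.2, the inclusion $N'\subseteq N^*$ is an $L$-equivalence for each $b$.

It remains to show that $N^\Lambda\subseteq N'$ is a Segal equivalence in the space directions for each $\tau$. By Lemma 2.2, we may fix $(x,g)$, and we may assume that it is separated in direction $j$. We may then also fix the walls in the other directions.

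What remains of $N'$ is a disjoint union of nerves of finite linear orders. Their elements are the intervals that no line meets during the time box. The subobject $N^\Lambda$ is either everything, or consists of the chains that do not enclose both lines of $\Lambda$ in direction $j$. There is an interval between those two lines. So on each linear order $I$ the inclusion is either the identity or of the form $I_{\le i'}\cup I_{\ge i}\subseteq I$ with $i\le i'$. These are Segal equivalences. ∎

**Proposition 4.7.**

1. *Each $\otimes_e$ preserves Segal equivalences in each variable.*
2. *Let $\otimes$ be any of the binary products. Up to Segal equivalence, the pushout-product of $\partial\square\to\square$ with itself under $\otimes$ is a cobase change of the cartesian pushout-product of $\partial\square\to\square$ and $\partial C_p\to C_p$. The attached cell is a crossing.*

*Proof.* By multilinearity, it suffices to prove (1) for the generators in (S1), with the other variables representable. This is Lemma 4.6(1).

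For (2), the source of the pushout-product is given by $N^\Lambda$, as in Lemma 4.6(2). The complement of $N^0$ in $N_{b,\tau}$ is open and closed. Shrinking the time grid towards the collision shows that it is equivalent to $\mathrm{Ch}(b)\times\mathrm{Ch}(\tau)$. So $N$ is obtained from $N^0$ by attaching one $2p$-dimensional cube along its boundary. Now apply $L$ in the time directions and use Lemma 4.6(2). ∎

### 4.4. Associativity

Our goal in this subsection is to prove the following.

**Proposition 4.8.** *The comparison maps $\phi$ are Segal equivalences when all inputs are globular.*

The main case is
$$\phi\colon\otimes_e(X\otimes Y,Z)\to\otimes_{e\circ_1e'}(X,Y,Z),$$
where $e'$ is binary and $Z=(Z_1,\dots,Z_m)$. For a map $f$ from the source to a Segal object, consider the following condition.

$(*)$ Let $X'\to X$ and $Y'\to Y$ be any maps whose sources are products of a proper cube and an object of $\mathcal V$. Then the restriction of $f$ to $\otimes_e(X'\otimes Y',Z)$ factors through $\psi$.

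**Lemma 4.9.** *Suppose that $X$, $Y$ and all $Z_i$ are cubes. Then $\phi$ is an epimorphism in $\mathcal P$, and every $f$ satisfying $(*)$ extends along $\phi$.*

*Proof.* Each input has at most one line in each direction. Let $v_0,v_1,\dots,v_m$ be the velocities of $e$. Up to homotopy, $e'$ has velocities $(0,\lambda u)$, where $u\in W$ is non-zero. We let $\lambda$ range over $(0,\lambda_0)$, where $\lambda_0$ is small in terms of $e$ and $u$.

Let $N$ be the nerve of $T(X,Y,Z)$ over the velocities $(v_0,v_0+\lambda u,v_1,\dots,v_m)$, for all these $\lambda$. By Proposition 3.6(2), $LN$ is the target of $\phi$.

*Step 1: the source of $\phi$.* A *cover* of a simplex of $N$ consists of finitely many disjoint closed intervals in each slot, moving with velocity $v_0$, such that:

- during the time box, the intervals stay in their slots and contain the lines of $X$ and $Y$ in their interiors;
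- at times on the walls, no vertex of a $Z_i$ lies in a product of the intervals.

Let $N_c\subseteq N$ be the open subobject of simplices that admit a cover.

The source of $\phi$ is a coend over the shape $a$ of the first input of $e$. As a functor of $a$, the outer factor is left Kan extended from the active maps, since every map in $\Delta^{\times p}$ factors uniquely as an active map followed by an inert one. So the coend is the realization of the semisimplicial two-sided bar construction on active maps, in which all slots are placed.

By Lemma 4.2 and Propositions 3.5(2) and 3.6(2), the $q$th term of this bar construction is obtained by applying $L$ to the space of simplices of $N$ equipped with a strictly nested chain of $q+1$ covers. The map $\phi$ forgets the chain.

The covers of a given simplex of $N_c$ form a topological poset. In the frame moving with velocity $v_0$, take smaller and smaller neighbourhoods of the sets swept out by the lines of $X$ and $Y$. This gives a decreasing sequence of covers that eventually lies below any compact family of covers. The poset therefore has a contractible nerve. By Lemma 2.2, $\phi$ is $L(N_c\to N)$.

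*Step 2: collisions of $X$ with $Y$.* Levelwise we have $N=N^0\amalg N^1$, where $N^1$ consists of the simplices in whose time box $X$ and $Y$ collide. Decompose $N_c$ in the same way. We claim that $L$ takes the square
$$\begin{array}{ccc}N_c^0&\longrightarrow&N_c\\ \downarrow&&\downarrow\\ N^0&\longrightarrow&N\end{array}\tag{4.1}$$
to a pushout for each $b$.

Suppose that $X$ and $Y$ have vertices $x,y$ in the same chamber of $w$, colliding at time $t_0$. Then $y(t)=x(t)+\lambda u(t-t_0)$. Let $z$ be a vertex of $Z_i$ in that chamber, meeting $x$ at time $t_z$. For $\mu\in[0,\lambda]$, it meets the moving point $x(t)+\mu u(t-t_0)$ at time
$$t_0+\big(1-\mu(v_i-v_0)^{-1}u\big)^{-1}(t_z-t_0).$$
These times form an arc starting at $t_z$. We choose $\lambda_0$ so that its diameter in the supremum norm is always at most $|t_z-t_0|/(m+2)$. Let $K$ be the union of these arcs; there are at most $m$ of them.

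Let $N_g\subseteq N$ be the union of $N^0$ and those simplices of $N^1$ whose time walls miss $K$. A cover contains the whole segment from $x$ to $y$, so $N_c\subseteq N_g$.

Parametrize $N^1$ by $\lambda$ and the data $(t_0,x,z,w,g)$, where $z$ now stands for all lines of the $Z_i$. For both $N_c^1$ and $N_g^1$, the permitted values of $\lambda$ form an initial open interval. In both cases this interval is non-empty exactly when $t_0$ lies inside a chamber of $g$ and $(x,z,w,g)$ is a simplex of the nerve of $T(\square,Z)$. Thus $N_c^1\to N_g^1$ is a levelwise equivalence. So (4.1) is a levelwise pushout if we replace $N$ by $N_g$.

It remains to see that $N_g\subseteq N$ is an $L$-equivalence. By Lemma 2.2, it suffices to treat a fibre. A non-trivial fibre has the form
$$G(\Omega\setminus\{t_0\},S)\cup G(\Omega,S\cup K)\subseteq G(\Omega,S),$$
where $t_0\in S$. This is an equality if $t_0\notin\Omega$, and also if $K\cap\Omega\subseteq\{t_0\}$.

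Otherwise, among the arcs meeting $\Omega$, take one with $\delta=|t_z-t_0|$ maximal, and choose a coordinate in which this distance is attained. In that coordinate, the gap between $t_0$ and the arc has length at least $\delta(m+1)/(m+2)$. Every other arc meeting $\Omega$ has diameter at most $\delta/(m+2)$. So there is a slab that misses $(S\cup K)\cap\Omega$ and separates $t_0$ from the chosen arc.

Lemma 3.2 applies to this slab for $G(\Omega,S)$, for both terms of the union, and for their intersection. The piece containing $t_0$ meets fewer arcs, so we conclude by induction. This proves the claim.

*Step 3: letting $\lambda$ tend to $0$.* The object $N^0$ is the nerve of the open subspace obtained by deleting the collisions of $X$ with $Y$. This subspace is a linear flow space even for $\lambda=0$. So we may extend $N_c^0\subseteq N^0$ over $[0,\lambda_0)$.

By Proposition 3.6(2), $LN^0$ is the same over $(0,\lambda_0)$, over $[0,\lambda_0)$ and over $\{0\}$. For $N_c^0$ the corresponding statement holds levelwise. To see this, record the positions of the lines at the lowest corner of the time box. Decreasing $\lambda$ then only shrinks the set swept out by $Y$ in the moving frame, so the permitted values of $\lambda$ again form an initial open interval.

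At $\lambda=0$, the lines of $X$ and $Y$ are at rest in the moving frame. Define a *mixed vertex* to be a choice of a line of $X$ or $Y$ in each direction that uses both inputs. A cover now exists exactly when, in addition to the conditions defining $N^0$, no mixed vertex meets a vertex of a $Z_i$ at a time on the walls.

By Proposition 3.6(1), $LN_c^0\to LN^0$ is therefore the localization, for each $b$, at the crossings of mixed vertices with vertices of the $Z_i$. By (4.1), the same is true of $\phi$. In particular, $\phi$ is an epimorphism, and $f$ extends along it if $f$ inverts these crossings.

*Step 4: the mixed crossings.* By the argument of Observation 4.5, it suffices to consider a crossing in a single chamber that contains only the colliding lines. The lines of the mixed vertex determine proper faces $X'\subseteq X$ and $Y'\subseteq Y$, and the crossing comes from $\otimes_e(X'\otimes Y',Z)$.

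The object $X'\otimes Y'$ is levelwise an $\infty$-groupoid, and the crossing involves no collision among the $Z_i$. So $\psi$ inverts it, and by $(*)$ so does $f$. ∎

*Proof of Proposition 4.8.* First let $e'$ be binary. Consider the following property of $(X,Y,Z)$: precomposition with $\phi$ is a monomorphism on maps to any Segal object, and its image contains every map satisfying $(*)$.

This property is preserved by colimits in each variable and by replacing an input with its Segal localization. It is also preserved by multiplying an input by $K\in\mathcal V$, as we see by cotensoring the Segal object with $K$. By Lemma 4.9 and (S1), it holds for all Segal inputs.

Now let $X$ and $Y$ be globular Segal objects. Then maps $X'\to X$ and $Y'\to Y$ as in $(*)$ factor through low objects $X''$ and $Y''$. The object $X''\otimes Y''\simeq X''\times Y''$ is low, so $\psi$ is an equivalence for it. Hence $(*)$ holds for every $f$, and $\phi$ is a Segal equivalence. Proposition 4.7(1) extends this to all globular inputs.

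If $e'$ is nullary, then $\otimes_{e'}()=\Delta[0]$ has no lines, and $\phi$ is an equivalence. The unary case is trivial. An operation of higher arity is homotopic to a composite of binary ones, so the remaining cases follow by induction and two-out-of-three. ∎

### 4.5. Completion

Restrict $\mathcal O$ to globular objects and apply Lemma 2.3, using Propositions 4.7(1) and 4.8. After passing to opposite categories, we obtain a presentably $\mathbb E_d$-monoidal structure on $\mathcal F$ with terminal unit.

For globular $X,Y$ and maps $\xi\colon\square\to X$ and $\eta\colon\square\to Y$, the cell of Proposition 4.7(2) gives a $2p$-morphism $\nu(\xi,\eta)$ in the $(\infty,n)$-category associated to $X\otimes Y$. We call it the *interchanger*.

**Lemma 4.10.** *Let $X,Y\in\mathcal F$.*

1. *After localization to $\mathrm{Cat}_n$, the map $X\otimes Y\to X\times Y$ is the localization at the interchangers.*
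2. *If $X=\Sigma^{p-1}J$ or $Y=\Sigma^{p-1}J$, then all interchangers are invertible.*

*Proof.* (1) For representable $X$ and $Y$, the map is levelwise the localization at all crossings, by Proposition 3.6(1). By Observation 4.5, a map to an $(\infty,n)$-category inverts these if it inverts the interchangers. This statement is preserved by products with objects of $\mathcal V$ and by colimits, which gives the general case.

(2) We treat $X=\Sigma^{p-1}J$; the other case is the same. We may assume that the two velocities differ by $\pm\mathrm{id}$. Every $\xi\colon\square\to X$ has an inverse $\xi'$ in the last direction. This gives a map $\Delta[1,\dots,1,2]\to X$ with faces $\xi$ and $\xi'$ whose composite is degenerate.

In $T((1,\dots,1,2),\mathbf 1)_{\mathbf 1}$, take a configuration with all lines placed. It has two collision times, which differ only in the last coordinate. A time box containing both represents the interchanger of the composite, because the composite is given by placing both lines in one slot. This interchanger is invertible, since a degenerate cube factors through a low object.

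Inserting a time wall writes this box as the composite of two crossings. Inserting a space wall identifies them with $\nu(\xi,\eta)$ and $\nu(\xi',\eta)$, each whiskered by invertible cells. Whiskering by an invertible cell induces an equivalence of the relevant mapping objects, so $\nu(\xi,\eta)$ has an inverse on one side. Exchanging the order of $\xi$ and $\xi'$ exchanges the two collision times and gives an inverse on the other side. ∎

*Proof of Theorem B.* We must check that tensoring with $Y\in\mathcal F$, on either side, takes each map $\Sigma^{j-1}J\to C_{j-1}$ of (S2) to an equivalence in $\mathrm{Cat}_n$.

For both its source and its target, tensoring with $Y$ agrees in $\mathrm{Cat}_n$ with taking the cartesian product with $Y$. For $\Sigma^{p-1}J$ this is Lemma 4.10. All the other objects involved are low, so Observation 4.4 applies to them. The cartesian product preserves these equivalences by (S2).

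By [Lur17, Proposition 2.2.1.9], the $\mathbb E_d$-monoidal structure descends to $\mathrm{Cat}_n$. Property (1) follows from Proposition 4.7(2) and (S2). Property (2) is Lemma 4.10(1). Property (3) follows from Observation 4.4, since the nerve of an $(\infty,p-1)$-category is low. ∎

## 5. Obstructions to commutativity

In this section we complete the proof of Theorem A. The obstruction comes from a contrast between directed and ordinary spheres: a directed sphere has no automorphisms, while permuting smash factors acts non-trivially on its classifying space.

**Lemma 5.1.** *Suppose $\mathrm{Cat}_n$ has a presentably $\mathbb E_d$-monoidal structure satisfying (a). Suppose also that $(\vec S^p)^{\wedge k}\simeq\vec S^{pk}$ for the induced smash product, where $1\le pk\le n$. Let $\xi_k$ be the permutation bundle of rank $k$ over $\mathrm{Conf}_k(\mathbb R^d)/\Sigma_k$. Then the fibrewise one-point compactification of $p\,\xi_k$ is a trivial pointed spherical fibration.*

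*Proof.* By (a), the classifying space functor is a localization compatible with $\otimes$, and so it is $\mathbb E_d$-monoidal. The induced structure on spaces has unit the point. It is therefore the cartesian one, since spaces form the unit of $\mathrm{Pr}^L$. The same then holds for pointed objects and smash products.

The $k$th smash power of $\vec S^p$ is thus a local system of pointed $(\infty,n)$-categories on $\mathrm{Conf}_k(\mathbb R^d)/\Sigma_k$, with fibre $\vec S^{pk}$. Its fibrewise classifying space is $(S^p)^{\wedge k}$ with the permutation action, which is the compactification of $p\,\xi_k$.

It now suffices to show that the space of pointed automorphisms of $\vec S^m$ is contractible. The $m$-fold endomorphism functor from pointed $(\infty,n)$-categories to $\mathbb E_m$-monoidal $(\infty,n-m)$-categories has a fully faithful left adjoint $B^m$ [GH15, §6.3]. Comparing universal properties shows that $\vec S^m$ is $B^m$ of the free $\mathbb E_m$-algebra on a point. The endomorphism space of this algebra is $\coprod_r\mathbb E_m(r)/\Sigma_r$. Composition multiplies the indices $r$, so the automorphisms form the contractible component $\mathbb E_m(1)$. ∎

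*Proof of Theorem A.* Suppose $d\le\rho(p)$. Restrict the structure of Theorem B along $\mathbb E_d\to\mathbb E_{\rho(p)}$. Its properties (2) and (1) imply (a) and (b), respectively.

Conversely, suppose we have a presentably $\mathbb E_d$-monoidal structure that is lax in dimension $p$. Condition (b) says that $\vec S^p\wedge\vec S^p\simeq\vec S^{2p}$. We have $\mathrm{Conf}_2(\mathbb R^d)/\Sigma_2\simeq\mathbb{RP}^{d-1}$, and $\xi_2$ is the sum of a trivial line and the tautological line bundle $\gamma$. By Lemma 5.1, $p\gamma$ is stably fibre homotopy trivial.

Adams showed that the order of $\gamma$ in $J(\mathbb{RP}^{d-1})$ is $2^s$, where $s$ is the number of integers $0<i\le d-1$ congruent to $0$, $1$, $2$ or $4$ modulo $8$ [Ada62, Ada65]. Hence $2^s$ divides $p$. This is equivalent to $d\le\rho(p)$. ∎

For the Gray product, smashing with $\vec S^p$ is $p$-fold suspension, and this property underlies the tensor product of categorical spectra [Mas26]. Our last result shows that it is incompatible with anything more than a braiding.

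**Proposition 5.2.** *Suppose a presentably $\mathbb E_d$-monoidal structure on $\mathrm{Cat}_\omega$ satisfies (a), and that for some $p\geq1$ we have $(\vec S^p)^{\wedge k}\simeq\vec S^{pk}$ for all $k$. Then $d\le2$.*

*Proof.* Otherwise we may restrict to $d=3$. Choose an odd prime $\ell$ not dividing $p$, and pull $p\,\xi_\ell$ back to $\mathrm{Conf}_\ell(\mathbb R^3)/(\mathbb Z/\ell)$.

The regular representation of $\mathbb Z/\ell$ is the sum of a trivial line and $(\ell-1)/2$ non-trivial complex characters. So the mod $\ell$ Thom class $U$ of this bundle satisfies
$$P^1U=p\,\tfrac{\ell-1}{2}\,x^{\ell-1}\,U,$$
where $x$ generates $H^2(B\mathbb Z/\ell;\mathbb F_\ell)$. The map from the mod $\ell$ cohomology of $B\mathbb Z/\ell$ to that of $\mathrm{Conf}_\ell(\mathbb R^3)/(\mathbb Z/\ell)$ is injective in degrees at most $2(\ell-1)$ [BLZ15, Theorem 6.1]. Thus $P^1U\ne0$, which contradicts Lemma 5.1. ∎

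We leave open whether a braided structure as in Proposition 5.2 exists on $\mathrm{Cat}_\omega$. By Theorem A, it would require $p$ to be even.
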